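\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\xx}{\mathfrak x}
\newcommand{\cc}{\mathfrak c}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Robust transitivity and L-spaces in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A robustly transitive or stably ergodic diffeomorphism of a closed
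3-manifold leaves a dominated plane field invariant. In general this
plane field is not known to be close to a foliation. We show that,
when it is coorientable, it nevertheless prevents the manifold from
being an L-space. In particular, the Weeks manifold and infinitely
many other closed hyperbolic 3-manifolds support neither robustly
transitive nor stably ergodic diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is
\emph{robustly transitive} if every diffeomorphism $C^1$-close to $f$
has a dense orbit. A volume preserving $C^{1+\epsilon}$ diffeomorphism
is \emph{stably ergodic} if all the volume preserving $C^{1+\epsilon}$
diffeomorphisms $C^1$-close to it are ergodic. Each property forces
$TM$ to have a dominated splitting \cite{dpu,bdp,am} (precise
statements are in the next section).

On surfaces this determines the manifold, which must be the torus
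\cite{mane}. In dimension three much is known if the splitting has
three bundles. Burago and Ivanov \cite{bi} showed that the center-stable
bundle is then approximated by Reebless foliations. So the obstructions
to such foliations apply, including the ones found on hyperbolic
manifolds in \cite{rss,cd,kmos}. But the splitting may have only two
bundles. In that case the obstructions of \cite{dpu,po1} assume that a
suitable foliation exists, and its existence is raised as a problem in
\cite{po1}. This is the difficulty behind the following question, whose
first part is in Potrie's ICM address \cite[Question 1]{po2}.

\begin{question}
Is there a closed 3-manifold without robustly transitive, or stably
ergodic, diffeomorphisms? Is there a hyperbolic one?
\end{question}

We answer both parts by means of an obstruction coming from Floer
homology.

\begin{theorem}\label{main}
Let $M$ be an L-space such that $H_1(M;\Z)$ has odd order. Then $M$
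supports no robustly transitive diffeomorphism. Moreover, no volume
preserving $C^1$ diffeomorphism of $M$ has a dominated splitting, and
so $M$ supports no stably ergodic diffeomorphism.
\end{theorem}

An L-space is a rational homology 3-sphere whose reduced monopole Floer
homology vanishes, with coefficients in $\Z/2$. By \cite{klt} one may
use Heegaard Floer homology instead. The theorem applies to the sphere,
to the double branched cover of every alternating knot \cite{os}, and
to many hyperbolic manifolds.

\begin{corollary}\label{hyperbolic}
There are infinitely many closed hyperbolic 3-manifolds, among them the
Weeks manifold, that support neither robustly transitive nor stably
ergodic diffeomorphisms. On each of them, a $C^1$-generic volume
preserving diffeomorphism has all its Lyapunov exponents equal to zero
almost everywhere.
\end{corollary}

The obstruction cannot be seen in the universal cover, or in the growth
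of the fundamental group. Indeed, some of the manifolds in Theorem
\ref{main} have finite covers that do support robustly transitive
diffeomorphisms (Remark \ref{covers}).

Our plan has a parallel in the work of F. Rodriguez Hertz, M. A. Rodriguez
Hertz and Ures on ergodicity in nilmanifolds \cite{rru}. They attach an
invariant plane field to a dynamical property and exclude its compact
leaves. Then, following \cite{bbi}, they confront an exponential growth
due to the dynamics with a bound due to the topology. Their plane field
is tangent to a foliation, and the bound comes from Novikov's theorem.
We have no foliation, so we need another growing quantity and another
bound.

In Section \ref{section.surfaces} we exclude closed tangent surfaces
and obtain a closed 2-form that is positive on the plane field. In
Section \ref{section.flux} we use the exponential growth of this form
to build a symplectic form on $M\times\R$ such that, in both ends,
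infinitely many slabs of unit width contain no short closed
characteristic. Sections \ref{section.monopoles}--\ref{section.lspace}
show that an L-space does not allow this. The Seiberg--Witten equations
on each level have a trivial solution, of action zero, and all the
other critical values decrease at a definite speed when we cross a
slab. On an L-space the trivial solution cancels against another one.
The two actions would then have to meet, which is impossible. Theorem
\ref{main} is proved in Section \ref{section.proof}.

The equations, and the kind of estimates we use, are due to Taubes
\cite{ta1,ta2}. So is the use of spectral flow to control the dependence
of the action on the large parameter. Action filtrations for these
equations appear in \cite{ht}, and differentiating a monotone critical
value is Struwe's device \cite{st}. The model for the result is the
theorem that L-spaces have no coorientable taut foliations
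\cite{kmos}. That theorem goes through the contact structures of
\cite{et}, which are not available here.

The case of two bundles requires no recurrence, and is contained in the
following statement.

\begin{theorem}\label{general}
Let $f$ be a $C^1$ diffeomorphism of a closed 3-manifold $M$ with a
dominated splitting $TM=E\oplus F$. Suppose that $F$ is an orientable
line bundle and that $f$ uniformly contracts area along $E$. Then $M$
is not an L-space.
\end{theorem}

The parity assumption in Theorem \ref{main} serves only to orient line
bundles. We do not construct a foliation transverse to $F$, and we do
not know whether there is always one.

\section{Preliminaries}\label{section.prelim}

A nontrivial continuous invariant splitting $TM=E\oplus F$ is
\emph{dominated} if there are $C>0$ and $\kappa<1$ such that
$\|Df^nv\|\le C\kappa^n\|Df^nw\|$ for all $n\geq 0$ and all unit
vectors $v\in E_x$, $w\in F_x$. We call it \emph{dissipative} if
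moreover $\dim E=2$, $\dim F=1$ and
$$|\det Df^n|_{E_x}|\le C\kappa^n\qquad(x\in M,\ n\ge0).$$
Having a dissipative splitting with $F$ orientable is a $C^1$-open
property. We say that $f$ is \emph{strongly partially hyperbolic} if
there is a dominated splitting $E^s\oplus E^c\oplus E^u$ into line
bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded.

\begin{theorem}[\cite{dpu,bdp}]\label{bdp}
If $f$ is a robustly transitive diffeomorphism of a closed 3-manifold,
then $f$ is strongly partially hyperbolic, or one of $f$ and $f^{-1}$
has a dissipative splitting.
\end{theorem}

Now let $M$ be an oriented rational homology 3-sphere. Fix a Riemannian
metric, a spin$^c$ structure with spinor bundle $S$ and Clifford
multiplication $\rho$, a spin$^c$ connection $B_0$, and a closed real
2-form $\varpi$. For a real 1-form $a$, let $\nabla_a$ and $D_a$ be the
covariant derivative and the Dirac operator of $B_0+ia$. The gauge
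invariant function
\begin{equation}\label{csd}
L(a,\Psi)=\frac12\int a\wedge da+\int a\wedge\varpi
+\frac12\int\langle D_a\Psi,\Psi\rangle
\end{equation}
is the Chern--Simons--Dirac functional with an exact perturbation. A
\emph{trajectory} is a solution of its downward gradient equation, that
is, of the Seiberg--Witten equations on $\R\times M$. Configurations
are taken up to gauge, and are \emph{reducible} if $\Psi=0$.

We use the following facts from the book of Kronheimer and Mrowka
\cite[Sections 10--16, 22--25, 29]{km}; see also \cite{ht}.
Coefficients are always in $\Z/2$.

\begin{enumerate}
\item[(F1)] The critical set of $L$ is compact. Trajectories along which
$L$ has bounded variation have subsequences that converge on compact
sets. The same holds along a convergent sequence of data, with further
perturbations tending to zero, and for the solutions in (F4).

\item[(F2)] There are arbitrarily small \emph{admissible} perturbations
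of $L$. Each defines two relatively $\Z$-graded complexes $\check C$
and $\hat C$, finite dimensional in each degree. Their generators are
the irreducible critical points and certain generators lying over the
reducible ones. A matrix entry of the differential is nonzero only if
a broken trajectory joins the two generators. The difference of degree
of two irreducible generators is the spectral flow of the extended
Hessian.

\item[(F3)] There is a chain map $j:\check C\to\hat C$ of degree zero.
It is the identity on irreducible generators, sends reducible
generators to sums of reducible ones, and does not increase $L$. Up to
isomorphism, the induced map $j_*$ depends only on $M$ and the spin$^c$
structure.

\item[(F4)] A path of metrics and 2-forms, constant outside a compact
interval, defines Seiberg--Witten equations on $\R\times M$. After an
arbitrarily small perturbation these give homogeneous chain maps
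between the complexes $\check C$ of the two ends, and between the
complexes $\hat C$. An entry is nonzero only if a broken solution
joins the two generators. Between irreducible generators, the entry
counts the solutions of index zero.
\end{enumerate}

By definition, $M$ is an \emph{L-space} if $j_*=0$ for every spin$^c$
structure \cite{kmos}.

\section{Tangent surfaces}\label{section.surfaces}

In this section $M$ is a closed oriented 3-manifold and $E$ is a
continuous cooriented plane field, which is therefore oriented. A
\emph{transversal} is a $C^1$ curve positively transverse to $E$. The
next lemma is an argument of Sullivan \cite{su}, which does not need
integrability.

\begin{lemma}\label{sullivan}
Either there is a smooth closed 2-form that is positive on $E$, or
there is a nonempty closed embedded $C^1$ surface tangent to $E$ that
meets each transversal at most once.
\end{lemma}

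\begin{proof}
Let $A_x$ be the open set of endpoints of nontrivial transversals
starting at $x$. A transversal that meets $\overline{A_x}$ lies in
$A_x$ from then on. Suppose that $A_x\ne M$, take $y\in\partial A_x$,
and choose coordinates in which $E_y$ is horizontal. For each
$\varepsilon>0$, all ascending segments near $y$ of slope at least
$\varepsilon$ are transversals. So, near $y$, the set $A_x$ is the
region above the graph of an $\varepsilon$-Lipschitz function. Hence
$\partial A_x$ is a surface that is differentiable at every point, with
tangent plane $E$. This is the second alternative.

If $A_x=M$ for all $x$, then every point lies on a smooth embedded
closed transversal. This has a neighborhood $S^1\times D^2$ in which
all the circles $S^1\times\{z\}$ are transversals. The pullback of a
bump form on $D^2$ is closed, nonnegative on $E$, and positive on $E$
near the given point. A finite sum of these forms is positive on $E$.
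\end{proof}

\begin{proposition}\label{taut}
There is a smooth closed 2-form positive on $E$ in each of the following
cases:
\begin{enumerate}
\item $E\oplus F$ is a dissipative splitting of $f$;
\item $f$ is transitive and strongly partially hyperbolic, and
$E=E^s\oplus E^c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Otherwise, let $\Sigma$ be the surface of Lemma \ref{sullivan}. A closed
surface tangent to $E$ contains a disc of uniform size about each of
its points. In the first case this contradicts the fact that the area
of $f^n(\Sigma)$ tends to zero.

In the second case, each $\Sigma_n=f^{-n}(\Sigma)$ meets each unstable
leaf at most once. Choose $n,k\ge1$ such that $\Sigma_n$ and
$\Sigma_{n+k}$ are very close in the Hausdorff metric. Sliding along
short unstable arcs is then a homeomorphism between them. These arcs
contract exponentially under $f^{-k}$, so $\Sigma_{n+ki}$ converges,
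as $i\to\infty$, to a compact set $\Sigma_\infty$ that meets each
unstable leaf at most once. The unstable leaves through $\Sigma_n$
fill an open set. Backward orbits from this open set accumulate only
on the nowhere dense set $\bigcup_{0\le i<k}f^{-i}(\Sigma_\infty)$,
which contradicts transitivity.
\end{proof}

\section{Growth of flux}\label{section.flux}

We consider families, indexed by $\sigma\in\R$, of smooth 1-forms
$\lambda_\sigma$ and smooth closed 2-forms $\Omega_\sigma$ on $M$. We
assume that $\lambda_\sigma$ is continuous and piecewise affine in
$\sigma$, with a discrete set of corners, and that
\begin{equation}\label{family}
\partial_\sigma\Omega_\sigma=d\lambda_\sigma,\qquad
\lambda_\sigma\wedge\Omega_\sigma>0.
\end{equation}
Thus $\Omega_\sigma+d\sigma\wedge\lambda_\sigma$ is a piecewise smooth
symplectic form on $M\times\R$. Let $Y_\sigma$ be the vector field in
the kernel of $\Omega_\sigma$ with $\lambda_\sigma(Y_\sigma)=1$.

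\begin{definition}
The family is \emph{wide} if there are $T>0$ and disjoint closed unit
intervals $I_k$, $k\in\Z$, tending to $\pm\infty$ as $k\to\pm\infty$,
with the following property. For $\sigma\in I_k$, the field $Y_\sigma$
has no periodic orbit of period at most $T$, and
$\int\lambda_\sigma\wedge\Omega_\sigma\ge1$.
\end{definition}

\begin{proposition}\label{wide}
If $M$ is oriented and $f$ has a dissipative splitting with $F$
orientable, then $M$ has a wide family.
\end{proposition}

\begin{proof}
After perturbing and squaring $f$, we may suppose that it is $C^\infty$
and preserves the orientations of $M$ and $F$. Let $X$ be the positive
unit vector field in $F$, and let $\zeta$ be a smooth 1-form with
$\zeta(X)>0$. Fix a narrow open cone field $\mathcal C$ about $X$, such
that nonzero vectors in its closure are positive for $\zeta$ and
positively transverse to $E$. Near each point, some coordinate function
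increases along all curves tangent to $\mathcal C$. So there is $T>0$
such that $\int_\gamma\zeta>T$ for every closed curve $\gamma$ tangent
to $\mathcal C$. Put $\zeta_n=(f^n)^*\zeta$.

Say that a closed 2-form $\Omega$ is \emph{$n$-good} if
$f^n_*\Omega=i_V\vol$ with $V\in\mathcal C$ and
$\int\zeta(V)\,\vol>1$. This is a $C^0$-open condition. It implies that
$\Omega$ is positive on $E$, that $\zeta_n\wedge\Omega>0$, that
$\int\zeta_n\wedge\Omega>1$, and that $\int_\gamma\zeta_n>T$ for every
closed orbit $\gamma$ of the kernel of $\Omega$.

We claim that, if $\Omega$ is closed and positive on $E$, then for all
large $n$ the forms $\Omega+t\,d\zeta_n$, $|t|\le1$, are $n$-good. Write
$f^n_*\Omega=i_{V_n}\vol$. By domination, the direction of $V_n$
converges uniformly to that of $X$. By contraction of area, the
restriction of $f^n_*\Omega$ to $E$ is at least $c\kappa^{-n}$ times the
area form, for some $c>0$. So $|V_n|\to\infty$ uniformly. The claim
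follows, because
$$f^n_*(\Omega+t\,d\zeta_n)=f^n_*\Omega+t\,d\zeta$$
and the last term is bounded independently of $n$.

Take $\Omega_0$ from Proposition \ref{taut} and $n_0$ from the claim. Put
$\lambda_\sigma=\zeta_{n_0}$ on $I_0=[0,1]$, and always let
$\Omega_\sigma=\Omega_0+\int_0^\sigma d\lambda_s\,ds$. Suppose that the
family is defined up to the right endpoint $b$ of $I_k$, that
$\lambda_b=\zeta_m$, and that $\Omega_b$ is $m$-good. Apply the claim to
$\Omega_b$ to get $n$. Interpolate affinely from $\zeta_m$ to $\zeta_n$
on $[b,b+\varepsilon]$, and put $\lambda_\sigma=\zeta_n$ on
$I_{k+1}=[b+\varepsilon,b+\varepsilon+1]$. Both $\zeta_m\wedge\Omega_b$
and $\zeta_n\wedge\Omega_b$ are positive. So, for small $\varepsilon$,
\eqref{family} holds and $\Omega_\sigma$ is $n$-good on $I_{k+1}$. The
construction for $\sigma<0$ is the same, with $t<0$ in the claim.
\end{proof}

\section{Monopoles in dimension 3}\label{section.monopoles}

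In this section and the next, $M$ is an oriented rational homology
sphere with a family satisfying \eqref{family}. We often omit the
index $\sigma$.

Let $g_\sigma$ be the metric for which $Y$ is a unit normal to
$\ker\lambda$, and whose restriction to $\ker\lambda$ is conformal to
that of a fixed reference metric and has area form $\Omega$. Then
$*\lambda=\Omega$, and $Y$ is divergence free. Take the spin$^c$
structure that has a unit spinor $\psi_0$ with
$\rho(\lambda)\psi_0=i\psi_0$. In an oriented orthonormal coframe
$e^1=\lambda,e^2,e^3$ we use the conventions of \cite{km}:
$$\rho(e^1)=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad
\rho(e^2)=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\rho(e^3)=\begin{pmatrix}0&i\\i&0\end{pmatrix},\quad
\psi_0=\begin{pmatrix}1\\0\end{pmatrix}.$$
The spinors $\rho(ia)\psi_0$, with $a$ real, fill the real orthogonal
complement of $i\psi_0$. For any spin$^c$ connection, the component of
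$D\psi_0$ along $i\psi_0$ is a multiple of $\operatorname{div}Y=0$. So
there is a unique connection $B_0$ with $D_0\psi_0=0$.

We identify the Hermitian bundles $S$ for different $\sigma$, keeping
$\psi_0$ fixed and using parallel transport in $\sigma$ on
$\psi_0^\perp\cong\ker\lambda$. All these data are continuous and
piecewise real analytic in $\sigma$, with values in each $C^k$.

For $r>0$ define the \emph{action}
\begin{equation}\label{action}
\A_{r,\sigma}(a,\psi)=\frac1r\int a\wedge da+\int a\wedge\Omega
+\int\langle D_a\psi,\psi\rangle .
\end{equation}
This is $\frac2rL(a,\sqrt r\,\psi)$, where $L$ is \eqref{csd} with
$\varpi=\frac r2\Omega$. Write $\psi=\alpha\psi_0+\beta$, with $\alpha$
a complex function and $\beta\perp\psi_0$. The critical points are the
solutions of
\begin{equation}\label{sw}
D_a\psi=0,\qquad
*da=-\frac r2\Big((1-|\alpha|^2+|\beta|^2)\lambda+\mu\Big),
\end{equation}
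where $\mu=\sum_{k=2,3}\langle i\rho(e^k)\psi,\psi\rangle e^k$ has norm
$2|\alpha||\beta|$. One of them is the \emph{trivial solution}
$\xx=(0,\psi_0)$, of action $0$. There is one reducible solution, with
$da=-\frac r2\Omega$. Its action is $-\frac r4H(\sigma)$, where
$H(\sigma)=\int b\wedge db$ for any primitive $b$ of $\Omega_\sigma$.
By \eqref{family},
\begin{equation}\label{helicity}
H'(\sigma)=2\int\lambda_\sigma\wedge\Omega_\sigma>0 .
\end{equation}

We shall use the notation
\begin{gather*}
\nabla\alpha=d\alpha+ia\alpha,\qquad
P=\rho(\nabla\alpha)\psi_0=D_a(\alpha\psi_0),\qquad
\xi=\im(\bar\alpha\nabla\alpha),\\
\nu=d\xi-da=\im(\overline{\nabla\alpha}\wedge\nabla\alpha)
-(1-|\alpha|^2)\,da,\\
e=|\nabla\alpha|^2+\frac r2(1-|\alpha|^2)^2,\qquad \En=\int e .
\end{gather*}
In the frame above, $P=(i\nabla_1\alpha,\ \nabla_2\alpha+i\nabla_3\alpha)$.
Therefore
\begin{equation}\label{algebra}
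\lambda\wedge\im(\overline{\nabla\alpha}\wedge\nabla\alpha)
=(|\nabla\alpha|^2-|P|^2)\,\vol,\qquad |\nabla_Y\alpha|\le|P| .
\end{equation}

In the rest of this section $\sigma$ lies in a compact interval $J$,
the number $r$ is large in terms of $J$, and $(a,\psi)$ is a critical
point. Constants $C$ may depend on $J$, but not on $r$ or $(a,\psi)$.

\begin{lemma}\label{pointwise}
We have $|\psi|\le2$, $|\nabla_a^k\psi|\le c_kr^{k/2}$ and
$|\nabla^kda|\le c_kr^{1+k/2}$, where the $c_k$ are universal
constants. (How large $r$ must be depends also on $k$.)
\end{lemma}

\begin{proof}
By \eqref{sw}, the Weitzenb\"ock formula for $D_a^2\psi=0$ reads
\begin{equation}\label{weitz}
\nabla_a^*\nabla_a\psi+\mathcal R\psi
+\frac r2\Big((|\psi|^2-1)\alpha\psi_0+(|\psi|^2+1)\beta\Big)=0,
\end{equation}
where the endomorphism $\mathcal R$ depends only on $\sigma$. The
maximum principle gives $|\psi|^2\le1+C/r$. In the metric $rg_\sigma$,
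unit balls are nearly Euclidean, the coefficients of \eqref{sw} are
nearly constant, and $\psi$ and $da$ are bounded by universal
constants. Elliptic regularity in a local Coulomb gauge gives the
remaining bounds.
\end{proof}

\begin{lemma}\label{integral}
We have
\begin{gather}
\int\big(|\nabla_a\beta|^2+|P|^2+r|\beta|^2\big)\le C\En/r,\label{beta}\\
\|\nu-e\,\Omega\|_{L^1}\le Cr^{-1/2}\En.\label{vorticity}
\end{gather}
Moreover, $\En=0$ only for $\xx$, and $\xx$ is a nondegenerate critical
point.
\end{lemma}

\begin{proof}
Since $\nabla_0^*\nabla_0\psi_0+\mathcal R\psi_0=0$, the component of
$(\nabla_a^*\nabla_a+\mathcal R)(\alpha\psi_0)$ orthogonal to $\psi_0$
is bounded by $C|\nabla\alpha|$. Pairing \eqref{weitz} with $\beta$ we get
$$\int|\nabla_a\beta|^2+\frac r2\int|\beta|^2
\le C\int\big(|\nabla\alpha||\beta|+|\beta|^2\big).$$
This and $P=-D_a\beta$ give \eqref{beta}. By \eqref{sw} and
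\eqref{algebra},
\begin{align*}
\lambda\wedge(\nu-e\Omega)
&=\Big(-|P|^2+\frac r2(1-|\alpha|^2)|\beta|^2\Big)\vol,\\
|i_Y(\nu-e\Omega)|
&\le2|P||\nabla\alpha|+Cr\big|1-|\alpha|^2\big||\beta|.
\end{align*}
Now \eqref{vorticity} follows from \eqref{beta} and the Cauchy--Schwarz
inequality. If $\En=0$, then $|\alpha|=1$, $\nabla\alpha=0$ and
$\beta=0$, so the solution is gauge equivalent to $\xx$.

Finally, let $(a,u\psi_0+\beta)$ solve the linearization of \eqref{sw}
at $\xx$. After an infinitesimal gauge transformation, $u$ is real. Put
$$P_1=\rho(du+ia)\psi_0,\qquad \En_1=\int(|du|^2+|a|^2+2ru^2).$$
Linearizing \eqref{weitz} and arguing as above, we get
$\int(|P_1|^2+r|\beta|^2)\le C\En_1/r$. The linearized curvature
equation gives $\lambda\wedge da=ru\,\vol$, and \eqref{algebra} gives
$2\lambda\wedge du\wedge a=(|du|^2+|a|^2-|P_1|^2)\vol$. Hence
$$\En_1-\int|P_1|^2=2\int\lambda\wedge d(ua)=2\int d\lambda\wedge ua
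\le Cr^{-1/2}\En_1 .$$
So $\En_1=0$, and $a$, $u$ and $\beta$ vanish.
\end{proof}

\begin{lemma}\label{speed}
At a critical point, $\partial_\sigma\A\le-\En/2$.
\end{lemma}

\begin{proof}
We have $\re\langle P,\alpha\psi_0\rangle=-\xi(Y)$, and $D_a$ is
self-adjoint. So, for every configuration,
$$\A=\frac1r\int a\wedge da+\int(a-\xi)\wedge\Omega
+2\re\int\langle P,\beta\rangle+\int\langle D_a\beta,\beta\rangle .$$
Differentiate in $\sigma$ with $a,\alpha,\beta$ fixed. The first term is
constant. By \eqref{family} and \eqref{vorticity}, the second has
derivative
$$\int(a-\xi)\wedge d\lambda=-\int\lambda\wedge\nu
=-\En+O(r^{-1/2}\En).$$
The derivative of the last two terms is bounded by
$C\int(|\nabla\alpha|+|\nabla_a\beta|+|\beta|)|\beta|$, which is at most
$C\En/r$ by \eqref{beta}.
\end{proof}

In the next lemma it is essential that $c_*$ does not depend on $J$.

\begin{lemma}\label{length}
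There is a universal constant $c_*>0$ with the following property.
Suppose that no $Y_\sigma$, $\sigma\in J$, has a periodic orbit of
period at most $T$. Then, for large $r$, every critical point other
than $\xx$ has $\En\ge c_*T$.
\end{lemma}

\begin{proof}
Let $Z=\{|\alpha|^2\le1/2\}$. We first show that $\int_Ze\ge\En/C$. Take
a smooth function $\phi$ with $\phi(t)=1/t$ for $t\ge1/2$, and put
$\nu'=d(\phi(|\alpha|^2)\xi)-da$. Outside $Z$ we have
$\xi/|\alpha|^2=a+d\arg\alpha$, so $\nu'=0$. On $Z$ we have $e\ge r/8$,
so $|\nu'|\le C(|\nabla\alpha|^2+|da|)\le Ce$. Also, $\nu-\nu'$ is the
differential of $(1-\phi(|\alpha|^2))\xi$, whose norm is at most
$Cr^{-1/2}e$. Using \eqref{vorticity} and integrating by parts,
$$\En\le\int\lambda\wedge\nu'+Cr^{-1/2}\En
\le C\int_Ze+Cr^{-1/2}\En,$$
as required.

Every orbit arc of length $T$ is embedded. So it is the core of a thin
embedded box $D\times[0,T]$ whose vertical segments are orbit arcs and
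whose last coordinate $t$ satisfies $|dt-\lambda|\le1/10$. Let
$\chi:D\to[0,1]$ be smooth, compactly supported, and equal to $1$ near
a smaller closed disc $D'$. Finitely many of the sets
$B'=D'\times[T/4,3T/4]$ cover $M$, with bounds uniform in $\sigma\in J$.
Choose one with $\int_{Z\cap B'}e\ge\En/C$, and put
$$m(t)=\int_{D\times\{t\}}\chi\,e\,\Omega,\qquad
n(t)=\int_{D\times\{t\}}\chi\,\nu .$$
Since $d\nu=0$ and $d\chi\wedge\Omega=0$, Stokes' theorem and
\eqref{vorticity} give
\begin{equation}\label{slices}
\int_0^T|m-n|\le Cr^{-1/2}\En,\qquad
\max n-\min n\le Cr^{-1/2}\En .
\end{equation}

Let $\Theta$ be the set of $t$ such that $D\times\{t\}$ meets $Z\cap B'$.
By Lemma \ref{pointwise}, $e\ge r/32$ on the ball of radius $cr^{-1/2}$
about any point of $Z$, with $c$ universal. At that scale the slices
are nearly flat, and they are nearly orthogonal to $Y$. So $m\ge c'$ on
$\Theta$, for a universal $c'>0$. Also $\int_\Theta m\ge\En/C>0$. By
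\eqref{slices}, for large $r$ some $t\in\Theta$ has
$n(t)\ge m(t)/2\ge c'/2$. Applying \eqref{slices} again,
$$\frac{c'T}2\le\int_0^Tm+Cr^{-1/2}\En\le3\En .\qedhere$$
\end{proof}

Since $\xx$ is nondegenerate, it continues to a generator of $\check C$
and $\hat C$ for every small admissible perturbation. We still call it
$\xx$, and we give it degree $0$. We say that a critical point of
$\A_{r,\sigma}$ is \emph{relevant} if it is a limit of generators of
degree $-1$, $0$ or $1$, along a sequence of admissible perturbations
tending to zero.

\begin{lemma}\label{spectral}
At a relevant irreducible critical point,
$|\partial_r\A|\le Cr^{-9/8}\En$.
\end{lemma}

\begin{proof}
We have $\partial_r\A=-r^{-2}\mathrm{cs}$, where
$\mathrm{cs}=\int a\wedge da$. We bound $\mathrm{cs}$ in two ways.

Let $b$ be the coexact primitive of $\nu$. Then $a-\xi+b$ is exact, and so
$$\mathrm{cs}=\int\xi\wedge(da-\nu)+\int b\wedge\nu .$$
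By \eqref{sw} and Lemmas \ref{pointwise} and \ref{integral},
\begin{gather*}
\|\xi\|_{L^2}^2\le C\En,\qquad \|da\|_{L^2}^2\le Cr\En,\qquad
\|\nu\|_{L^1}\le C\En,\\
|\xi|\le Cr^{1/2},\qquad |\nu|\le Cr.
\end{gather*}
Elliptic theory and the Sobolev inequality give
$\|b\|_{L^3}\le C\|\nu\|_{L^{3/2}}$. Hence
\begin{equation}\label{cs1}
|\mathrm{cs}|\le Cr^{1/2}\En+Cr^{2/3}\En^{4/3}.
\end{equation}

The second bound is
\begin{equation}\label{cs2}
|\mathrm{cs}|\le Cr^{3/2}.
\end{equation}
For contact forms, the underlying spectral flow estimate is in
\cite{ta1}, and with this exponent in \cite{cs}. We use the following
estimate of Cheeger--Gromov type \cite{cg,ra}. Consider a Dirac
operator $D$ on a closed 3-manifold of injectivity radius at least $1$.
Suppose that the curvatures of the metric and of the connection, and a
sufficient fixed number of their derivatives, are bounded. Then
$|\eta(D)|$, and the number of eigenvalues in a given bounded interval,
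are at most a constant times the volume. The constant depends only on
those bounds and on the interval. Indeed, the heat trace at time $1$ is
bounded by a multiple of the volume. This controls the number of
eigenvalues and the part $t\ge1$ of
$$\eta(D)=\pi^{-1/2}\int_0^\infty t^{-1/2}
\operatorname{Tr}(De^{-tD^2})\,dt.$$
For $t\le1$, the pointwise trace of $De^{-tD^2}$ is uniformly
$O(t^{1/2})$, by the local cancellation of \cite{bf}.

By Lemma \ref{pointwise} this estimate applies in the metric
$rg_\sigma$, whose volume is $O(r^{3/2})$. Return to the metric
$g_\sigma$. The extended Hessian of $L$ at $(a,\sqrt r\psi)$ is the direct
sum of $D_a$ and a fixed operator of Dirac type on 1-forms and
functions, plus a term of order zero and norm at most $C\sqrt r$. The
direct sum has $O(r^{3/2})$ eigenvalues in $[-C\sqrt r,C\sqrt r]$. So the
kernel of the Hessian has dimension $O(r^{3/2})$, and removing the term
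of order zero produces a spectral flow $O(r^{3/2})$. The same holds at
$\xx$. Since $(a,\psi)$ is relevant, (F2) shows that the spectral flow
from $D_0$ to $D_a$ is $O(r^{3/2})$.

By the index theorem \cite{aps}, this spectral flow equals
$$\pm\frac1{8\pi^2}\int a\wedge(da-iF_0),$$
up to the eta invariants and the dimensions of the kernels of $D_0$ and
$D_a$, which are $O(r^{3/2})$. Here $F_0$ is the curvature of $B_0$ on
the determinant line. It is exact, so
$|\int a\wedge F_0|\le C\|da\|_{L^1}\le Cr$. This proves \eqref{cs2}.

The lemma follows from \eqref{cs1} and \eqref{cs2}, because
$$\min\big(r^{3/2},r^{2/3}\En^{4/3}\big)
\le(r^{3/2})^{1/4}(r^{2/3}\En^{4/3})^{3/4}=r^{7/8}\En .\qedhere$$
\end{proof}

\section{The action filtration}\label{section.filtration}

We treat two complexes at once. Let $C^+$ be $\hat C$, and let the
\emph{height} of a generator be its perturbed action. Let $C^-$ be the
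transpose of $\check C$, with the signs of the degrees reversed, and
let the height of a generator be minus its perturbed action. The height
of a chain is the largest height of a generator that appears in it. In
both cases the differential $\partial$ lowers the degree by one and
does not increase the height.

\begin{definition}\label{killed}
Fix $(r,\sigma)$, and let $d\ge0$ and $h>0$. We say that property
$\mathsf K^\pm(d,h)$ holds if there are arbitrarily small admissible
perturbations for which $C^\pm$ has a chain $w$ of degree $1$ such that
\begin{itemize}
\item $w$ has height at most $d+h$;
\item $\partial w$ has height at most $h$, and $\xx$ appears in
$\partial w$.
\end{itemize}
If this holds for every $h>0$, we say that $\xx$ is \emph{killed in
$C^\pm$ at height $d$}.
\end{definition}

In this section $p(s)=(r(s),\sigma(s))$, $s\in[0,1]$, is a piecewise
analytic path along which $\xx$ is nondegenerate. We write $\A_s$ for
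$\A_{p(s)}$.

\begin{lemma}\label{continuation}
There are $G,K,\delta>0$ with the following property. Let
$|s-s'|<\delta$ and $\varepsilon>0$. For all sufficiently small
admissible perturbations at $p(s)$ and $p(s')$, there is a chain map
$\Phi:C^\pm(s)\to C^\pm(s')$ such that:
\begin{enumerate}
\item $\Phi$ increases heights by at most $K|s-s'|+\varepsilon$;
\item $\xx$ appears in $\Phi\xx$, and so $\Phi$ preserves degrees;
\item if $\cc\ne\xx$ is a generator of height at most $G$, then $\xx$
appears neither in $\partial\cc$ nor in $\Phi\cc$.
\end{enumerate}
\end{lemma}

\begin{proof}
We give the proof for $C^+$. For $C^-$ one transposes the map from
$s'$ to $s$. Let $\Phi$ be the map of (F4) for a path that goes from
$p(s)$ to $p(s')$ in unit time, pausing at corners, with speed
$|\dot p|\le C|s-s'|$. In this proof, constants may depend on the
whole path, including $r$.

First omit the small perturbations. In temporal gauge, a solution
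$\gamma(t)=(a,\Psi)$ satisfies $\dot\gamma=-\grad L+Q$. The term $Q$
comes from the variation of the metric and of $B_0$, and
$\|Q\|_{L^2}\le C|\dot p|(1+\|\Psi\|_{L^2})$. For every configuration,
the Weitzenb\"ock formula gives
$$N:=1+\|da\|_{L^2}^2+\|\nabla_a\Psi\|_{L^2}^2+\|\Psi\|_{L^4}^4
\le C(1+\|\grad L\|_{L^2}^2).$$
Since $b_1(M)=0$, both $|L|$ and $|\partial_pL|$ are at most $CN$. So,
for small $\delta$,
\begin{equation}\label{almost}
\frac d{dt}\A\le-\frac2r\|\grad L\|^2+C|\dot p|(1+\|\grad L\|^2)
\le-\frac1r\|\grad L\|^2+C|\dot p| .
\end{equation}
The critical values are bounded, so by (F1) the small perturbations
change the integrated inequality by an amount that tends to zero with
them. This proves (1).

By nondegeneracy, $\xx$ has a closed neighborhood $U$, uniform in $s$,
such that a trajectory that stays in $U$ on a half line converges to
$\xx$, and one that stays in $U$ for all time is constant. There is
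$G>0$ such that the action varies by at least $2G$ along every
nonconstant trajectory asymptotic to $\xx$. Otherwise, translating to a
time when the trajectory is on $\partial U$ and using (F1), we would
find a critical point on $\partial U$.

Suppose that (3) fails along a sequence in which $s-s'$ and the
perturbations tend to zero. The only generator in $U$ is $\xx$, so the
broken solution from $\cc$ to $\xx$ enters $U$ for a last time.
Translate to that time and pass to the limit. We get a nonconstant
trajectory asymptotic to $\xx$, and by \eqref{almost} its action varies
by at most $G$. This is a contradiction.

In the same way, along such a sequence all solutions from $\xx$ to
$\xx$ converge uniformly to the constant one. By exponential decay at a
nondegenerate critical point, they converge also in the Sobolev norms
on $\R\times M$. The linearization at the constant solution is
invertible. By the implicit function theorem there is exactly one
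solution from $\xx$ to $\xx$, and it is regular of index zero. This
proves (2).
\end{proof}

\begin{lemma}\label{slopes}
Let $c:[0,1]\to\R$ be Lipschitz. For almost every $s$, each critical
point $\cc$ of $\A_s$ with $\A_s(\cc)=c(s)$ satisfies
$c'(s)=(\partial_s\A_s)(\cc)$.
\end{lemma}

\begin{proof}
Work on an interval where the data are analytic, and in the Coulomb
slice of a fixed metric. There the critical point equation is given by
a real analytic Fredholm map of Sobolev spaces. By Lyapunov--Schmidt
reduction, the set of pairs $(s,\cc)$ with $\cc$ critical for $\A_s$ is
locally a finite dimensional real analytic set. Hence it is a
countable union of submanifolds. On each of them,
$d\A=(\partial_s\A_s)\,ds$.

By Sard's theorem we may discard the critical values of the function
$s$ on these submanifolds. Near a regular point of $s$, the action is a
smooth function $\varphi(s)$ with $\varphi'=\partial_s\A_s$. Countably
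many such functions suffice. For each of them, $c'=\varphi'$ almost
everywhere on the set $\{c=\varphi\}$.
\end{proof}

\begin{proposition}\label{persistence}
Let $v\ge0$ be a step function on $[0,1]$, and fix a sign. Suppose
that, for almost every $s$, each relevant critical point $\cc$ with
$\pm\A_s(\cc)>0$ satisfies $\pm(\partial_s\A_s)(\cc)\le-v(s)$. If $\xx$ is
killed in $C^\pm$ at height $W$ at the point $p(0)$, then
$\int_0^1v\le W$.
\end{proposition}

\begin{proof}
Suppose not. Put $d(s)=W-\int_0^sv$, and let $s_1$ be the first zero of
$d$. For $s\in[0,s_1]$, let $m(s)$ be the infimum of the $h\in(0,G)$
such that $\mathsf K^\pm(d(s),h)$ holds at $p(s)$. Put $m(s)=G$ if there
is no such $h$. Thus $m(0)=0$.

The function $m$ is Lipschitz. Indeed, let $w$ be a chain as in
Definition \ref{killed} at $p(s)$, with $h<G$. By parts (2) and (3) of
Lemma \ref{continuation}, $\xx$ appears in
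$\partial\Phi w=\Phi\partial w$. By part (1),
$m(s')\le m(s)+(K+\max v)|s-s'|$ whenever $|s-s'|<\delta$.

Suppose that $0<m(s)<G$. Then one of the positive numbers $m(s)$ and
$d(s)+m(s)$ equals $\pm\A_s(\cc)$ for a relevant critical point $\cc$.
Otherwise, by (F1), for all small perturbations no generator of degree
$0$ or $1$ has its height in a fixed neighborhood of either number. A
chain that serves for $h$ slightly above $m(s)$ then serves for $h$
slightly below $m(s)$, which is absurd.

By Lemma \ref{slopes}, at almost every such $s$ we have $m'\le-v$ or
$d'+m'\le-v$. As $d'=-v$, in both cases $m'\le0$. It follows that $m$
vanishes identically. At $s_1$ we obtain a chain of degree $1$ and
height less than $G$ in whose boundary $\xx$ appears. This contradicts
part (3) of Lemma \ref{continuation}.
\end{proof}

\section{L-spaces}\label{section.lspace}

The next lemma is the only place where we use that $j_*=0$.

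\begin{lemma}\label{dichotomy}
Let $M$ be an L-space, and let $\xx$ be nondegenerate at $(r,\sigma)$.
Let $W$ be larger than the absolute values of all the critical values
of $\A_{r,\sigma}$. Then $\xx$ is killed at height $W$ in $C^+$ or in
$C^-$.
\end{lemma}

\begin{proof}
Take a small admissible perturbation, so that all the generators have
action in $(-W,W)$. Let $V\subset\check C_0$ be the span of the
generators whose action is at most that of $\xx$.

Suppose that $\xx$ appears in some cycle $z\in V$. By (F3), $\xx$ appears
in $jz$, and $jz$ has the same height as $\xx$. Since $j_*=0$, we have
$jz=\partial w$ for some $w\in C^+$ of degree $1$.

Otherwise, the linear form ``coefficient of $\xx$'' vanishes on the
kernel of $\partial|_V$. So it agrees on $V$ with $w\circ\partial$, for
some linear form $w$ on $\check C_{-1}$. Regard $w$ as a chain of degree
$1$ in $C^-$. Its boundary is $\xx$ plus generators of larger action,
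that is, of smaller height.

One of the two cases occurs along a sequence of perturbations tending
to zero, and along it the height of $\xx$ tends to zero.
\end{proof}

\begin{theorem}\label{nowide}
An L-space has no wide family.
\end{theorem}

\begin{proof}
Suppose that it has one. By \eqref{helicity}, $H$ is increasing and
tends to $\pm\infty$ as $\sigma\to\pm\infty$. We make the following
choices, in this order.

Choose $\sigma_-<\sigma_+$ with $H(\sigma_-)<0<H(\sigma_+)$, and put
$J=[\sigma_--1,\sigma_++1]$. Choose $r_0\ge1$ so that Lemmas
\ref{integral}, \ref{speed} and \ref{spectral} hold on $J$ for
$r\ge r_0$, and so that the constant of Lemma \ref{spectral} satisfies
\begin{equation}\label{choice}
Cr^{-9/8}\le\tfrac1{32}r^{-17/16}\qquad(r\ge r_0).
\end{equation}
Let $W$ be as in Lemma \ref{dichotomy} at $(r_0,\sigma_-)$. Choose an
integer $N>2W/(c_*T)$, and a compact interval $J'\supset J$ that
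contains $N$ of the intervals $I_k$ on each side of $J$. Finally choose
$R>r_0$ so that, for $r=R$, Lemmas \ref{integral} and \ref{speed} hold
on $J'$ and Lemma \ref{length} holds on each of those $2N$ intervals.

Suppose first that $\xx$ is killed in $C^+$ at height $W$. Consider the
path with the following three legs, starting at $(r_0,\sigma_-)$.
\begin{enumerate}
\item Keep $r=r_0$ and increase $\sigma$ to $\sigma_+$. By Lemma
\ref{speed}, the derivative of the action is nonpositive at every
critical point.

\item Increase $r$ from $r_0$ to $R$, with
$\sigma=\sigma_++r_0^{-1/16}-r^{-1/16}\in J$. Here $H>0$, so the
reducible solution has negative action. At a relevant irreducible
critical point, Lemmas \ref{speed} and \ref{spectral} and
\eqref{choice} give
$$\partial_r\A+\tfrac1{16}r^{-17/16}\,\partial_\sigma\A
\le\big(Cr^{-9/8}-\tfrac1{32}r^{-17/16}\big)\En\le0 .$$

\item Keep $r=R$ and increase $\sigma$ to the right endpoint of $J'$.
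Again $\partial_\sigma\A\le0$ at every critical point. On $N$ unit
intervals, Lemma \ref{length} improves this to
$\partial_\sigma\A\le-c_*T/2$ at every critical point of nonzero action.
\end{enumerate}
Proposition \ref{persistence} applies to this path with
$\int v=Nc_*T/2>W$. This is a contradiction.

Suppose now that $\xx$ is killed in $C^-$ at height $W$. Increase $r$
from $r_0$ to $R$ with $\sigma=\sigma_--r_0^{-1/16}+r^{-1/16}$, and then
decrease $\sigma$ to the left endpoint of $J'$. Here $H<0$, so $-\A$ is
negative at the reducible solution. The estimates in (2) and (3) hold
for the derivative of $-\A$ along this path. Proposition
\ref{persistence} gives the same contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{section.proof}

An L-space is orientable, so Theorem \ref{general} follows from
Proposition \ref{wide} and Theorem \ref{nowide}.

Let $M$ be as in Theorem \ref{main}. Then $H^1(M;\Z/2)=0$, and every
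real vector bundle over $M$ is orientable. By Theorem \ref{general}, no
diffeomorphism of $M$ has a dissipative splitting.

Suppose that $f$ is robustly transitive. By Theorem \ref{bdp} it must be
strongly partially hyperbolic. Proposition \ref{taut} gives a closed
2-form that is positive on $E^s\oplus E^c$. By \cite[Theorems 4.1 and
7.2]{bi}, there are foliations with $C^1$ leaves whose continuous
tangent plane fields are arbitrarily close to $E^s\oplus E^c$. The
closed form is positive on one of them, which is therefore taut and
cooriented. An L-space has no such foliation. This is proved in
\cite{kmos} for smooth foliations, and extends to this regularity by
\cite{bo,kr}. So $f$ does not exist.

Suppose now that $f$ preserves volume and has a dominated splitting
$E\oplus F$. Replacing $f$ by $f^{-1}$ and exchanging the bundles if
necessary, we have $\dim E=2$. Put $\Delta_n=|\det Df^n|_{E_x}|$ and
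$u_n=\|Df^n|_{F_x}\|$. Preservation of volume gives $\Delta_nu_n\le C$,
and domination gives $\Delta_n\le C\kappa^{2n}u_n^2$. Hence
$\Delta_n^3\le C\kappa^{2n}$, and the splitting is dissipative, which
is impossible. Stably ergodic diffeomorphisms have a dominated
splitting \cite{am}, so Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{hyperbolic}]
The Weeks manifold has first homology $\Z/5\oplus\Z/5$, and
$p$-surgery on the $(-2,3,7)$ pretzel knot has first homology $\Z/p$.
The former is an L-space, and so is the latter for $p\ge18$
\cite{kmos}. This knot is hyperbolic, so by Thurston's Dehn surgery
theorem all but finitely many of these surgeries are hyperbolic. Take
$p$ odd and apply Theorem \ref{main}. Finally, a $C^1$-generic volume
preserving diffeomorphism either has a dominated splitting or has only
zero Lyapunov exponents almost everywhere; see \cite{rh} and
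\cite[Theorem B]{acw}.
\end{proof}

\begin{remark}\label{covers}
For odd $p\ge13$, the result of $p$-surgery on the right-handed trefoil
satisfies the hypotheses of Theorem \ref{main}. It is a Seifert
manifold with hyperbolic base and nonzero Euler number. So it is
finitely covered by a circle bundle of Euler number $\pm1$ over a
hyperbolic surface, and this bundle covers the unit tangent bundle of
the surface. It therefore has a transitive Anosov flow, and robustly
transitive diffeomorphisms by \cite{bd}. Thus the existence of robustly
transitive diffeomorphisms does not pass from a finite cover to the
manifold it covers.
\end{remark}

\end{document}
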